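\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ma}{\mathsf a}
\newcommand{\muu}{\mathsf u}
\newcommand{\tr}{\operatorname{tr}}

\title[Joint level sets in the Lagrange spectrum]{Joint level sets in the Lagrange spectrum and intersections of continued fraction Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k(x)$ be the best constant of Diophantine approximation of $x$, and let $D(\eta)$ be the Hausdorff dimension of $k^{-1}((-\infty,\eta])$. We prove that if $\eta,\eta'$ exceed an absolute constant and $\psi$ is any nonconstant real analytic function other than a rational M\"obius map, then the set where $k(x)=\eta$ and $k(\psi(x))=\eta'$ has dimension exactly $D(\eta)+D(\eta')-1$. The upper bound comes from an analogue for the Gauss map of Furstenberg's intersection conjecture, which we establish in large dimension. We also show that the quadratic forms which attain their minimum and have a given large Markov value $t$ form a set of dimension $2D(t)-1$ when $t$ is irrational, and $D(t)$ when $t$ is an integer.
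\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The best constant of Diophantine approximation of an irrational number $x$ is
$$k(x)=\limsup_{q\to\infty}\frac{1}{q\operatorname{dist}(qx,\Z)},$$
and we put $k=\infty$ on $\mathbb Q$. The finite values of $k$ make up the \emph{Lagrange spectrum}. The \emph{Markov value} of a real indefinite binary quadratic form $Q$ is $\sqrt{\operatorname{disc}Q}/\inf_{\Z^2\setminus\{0\}}|Q|$, and the finite Markov values make up the \emph{Markov spectrum}.

Both quantities can be read from continued fractions (see \cite{CF}). For a sequence $(a_i)_{i\in\Z}$ of positive integers put
$$\lambda_i=[a_i;a_{i+1},\dots]+[0;a_{i-1},a_{i-2},\dots].$$
Then $k([a_0;a_1,\dots])=\limsup_{i\to\infty}\lambda_i$, and a form with roots $[a_0;a_1,\dots]$ and $-[0;a_{-1},\dots]$ has Markov value $\sup_i\lambda_i$. Let $C_N$ be the set of $[0;a_1,a_2,\dots]$ with all $a_i\le N$. Hall \cite{H} showed that $C_4+C_4$ is an interval, which implies that both spectra contain a half-line. Freiman \cite{Fr} found that the largest such half-line begins at $c_F=4.5278\dots$.

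Write $HD$ for Hausdorff dimension. Moreira \cite{M} proved that
$$D(\eta)=HD(k^{-1}((-\infty,\eta]))$$
is continuous. Moreira and Villamil \cite{MV} then proved that $HD(k^{-1}(\eta))=D(\eta)$ on the closure of the interior of the spectra, in particular for $\eta\ge c_F$. This answered a question of Bugeaud and Cheung on the continuity of $HD(k^{-1}(\eta))$.

Much less is known about two related numbers, such as $x$ and $x+\alpha$, or $x$ and $x^2$. Davenport \cite{Da} showed that both can be badly approximable, and Schmidt \cite{Sc} showed that this happens on a set of dimension one. When the two constants of approximation are bounded, thickness gives lower bounds for the dimension \cite{FY}, but not its value.

Marstrand's slicing theorem \cite{Ma} gives an upper bound for almost every $\alpha$, and Moreira and Yoccoz \cite{MY} proved that generic pairs of large Cantor sets have translates that intersect stably. Recently Algom, Rodriguez Hertz and Wang \cite{ARW} obtained absolute continuity of convolutions for fixed nonlinear pairs. None of these results determines the dimension of a prescribed intersection. Our main result does.

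\begin{theorem}\label{main}
There is an absolute constant $\eta_0$ with the following property. Let $\psi$ be a nonconstant real analytic function on an open interval which is not a M\"obius map with rational coefficients. Then for all $\eta,\eta'\ge\eta_0$,
\begin{align*}
HD\{x:k(x)=\eta,\ k(\psi(x))=\eta'\}&=HD\{x:k(x)\le\eta,\ k(\psi(x))\le\eta'\}\\
&=D(\eta)+D(\eta')-1.
\end{align*}
\end{theorem}

The theorem applies to $x^2$, to $e^x$, and to $x+\alpha$ and $\alpha x$ for every irrational $\alpha$, including Liouville numbers. Every excluded map is a true exception: if $\psi$ has an integer matrix of determinant $\pm n$, then $k(\psi(x))\le nk(x)$, so the first set is empty for $\eta'>n\eta$.

Furstenberg \cite{Fu} conjectured that closed sets invariant under $\times2$ and $\times3$ always intersect in no more than the expected dimension. This was proved by Shmerkin \cite{Sh} and Wu \cite{W}, who use the irrational rotation that governs the ratio of the two scales. For two sets invariant under the Gauss map $G$ there is no such rotation, and the bound fails for some rational maps.

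Call $\psi$ \emph{regular} on a compact interval if it is real analytic near it, $\psi'$ has no zero on it, and either $\psi$ is a M\"obius map outside $\mathrm{PGL}_2(\mathbb Q)$ or its Schwarzian derivative has no zero on it. Write $\overline{BD}$ for upper box dimension.

\begin{theorem}\label{slice}
There are absolute constants $\beta_0>0$ and $N_0$ such that:
\begin{enumerate}
\item If $E,E'\subset C_N$ are compact, $G(E)\subset E$, $G(E')\subset E'$, and $\psi$ is regular on $I$, then
$$\overline{BD}\{x\in E\cap I:\psi(x)\in E'\}\le\max\{HD(E)+HD(E')-1,\ 1-\beta_0\}.$$
\item If $N\ge N_0$ and $s\in[1/2,3/2]$ is irrational, then
$$HD(C_N\cap(s-C_N))=2HD(C_N)-1.$$
\end{enumerate}
\end{theorem}

Finally, we find the counterpart for quadratic forms of the theorem of \cite{MV}. Up to scaling and equivalence, the forms with Markov value $t$ that attain their infimum are parametrized by
$$\mathcal F(t)=\{\xi\in\R:\ |(p-\xi q)(p-(\xi-t)q)|\ge1\ \text{ for all }(p,q)\in\Z^2\setminus\{0\}\}.$$

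\begin{theorem}\label{forms}
Let $t\ge\eta_0$. Then $HD(\mathcal F(t))=2D(t)-1$ if $t$ is irrational, and $HD(\mathcal F(t))=D(t)$ if $t$ is an integer.
\end{theorem}

So for forms the dimension is discontinuous at every large integer. The constants $\eta_0,\beta_0,N_0$ depend on an exponent from \cite{LMW} and are not computed here. We do not know whether Theorems \ref{main} and \ref{forms} hold from $c_F$ on, or whether $1-\beta_0$ can be replaced by $0$ in Theorem \ref{slice}.

The proof describes the relative position of two Cantor sets, near a point and at a given scale, by a pair of lattices. For most pairs the two sets are independent at finer scales, by a Fourier estimate taken from Kaufman's proof \cite{K} of Marstrand's projection theorem. The effective equidistribution theorem of Lindenstrauss, Mohammadi and Wang \cite{LMW} shows that exceptional pairs are rarely visited, except near rational maps. We control the latter visits in the manner of Dani and Margulis \cite{DM}. In large dimension these savings give a recursion that is sharp in both directions. We use it as in the removal method of Peres and Schlag \cite{PS}, and we reach exact levels by inserting sparse words as in \cite{MV}.

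\section{Preliminaries}

\subsection{Continued fractions and Cantor sets}

For $Y\subset\R$, let $|Y|$ be its Lebesgue measure and $Y(\rho)$ its closed $\rho$-neighbourhood. For a word $w=(a_1,\dots,a_j)$ of length $|w|=j$, put
$$\gamma_w(y)=[0;a_1,\dots,a_j+y],\qquad I(w)=\gamma_w([0,1]).$$
The map $\gamma_w$ has an integer matrix of determinant $(-1)^j$, and its pole lies in $(-\infty,-1]$. We use the standard estimates (see \cite{M,CF})
\begin{equation}\label{dist}
\tfrac12|I(w)||I(w')|\le|I(ww')|\le2|I(w)||I(w')|,\qquad |I(w)|\le2^{-|w|}.
\end{equation}
Also, $C_N\cap I(w)$ is at distance at least $c(N)|I(w)|$ from the rest of $C_N$. We have $k\le N+2$ on $C_N$, and $HD(C_N)\to1$ by Jarn\'ik's theorem \cite{J}. The function $k$ is invariant under $\mathrm{GL}_2(\Z)$.

The \emph{followers} of a compact set $E\subset C_N$ are the nonempty sets
$$E_w=\{y\in C_N:\gamma_w(y)\in E\}.$$
Two followers are \emph{$j$-equivalent} if their elements have the same initial words of length $j$. Their Hausdorff distance is then at most $2^{-j}$. We call $E$ \emph{invariant} if $G(E)\subset E$. The next two lemmas are proved in the appendix.

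\begin{lemma}\label{sft}
If $E\subset C_N$ is compact and invariant and $HD(E)<d\le1$, then $E$ lies in a compact invariant set $\tilde E\subset C_N$ which has finitely many followers and satisfies $|\tilde E(\rho)|=O(\rho^{1-d})$.
\end{lemma}

\begin{lemma}\label{gaps}
There is an absolute $c>0$ such that, for $N\ge4$, the bounded gaps of $C_N$ have length at most $1/(cN)$, and the distance between two of them is at least $cN$ times the length of the shorter one.
\end{lemma}

\subsection{Results on the Lagrange spectrum}

The following is contained in \cite[Proposition 3.7 and Section 3.3]{MV}, together with the continuity of $D$.

\begin{theorem}[Moreira--Villamil]\label{mv}
Let $\eta>c_F$ and $d<D(\eta)$. There are transitive subshifts of finite type $\Sigma_0\subset\Sigma_1\subset\cdots$, all containing the constant sequence $\overline1$, such that the numbers $t_j=\max_{\Sigma_j}\lambda_0$ satisfy $t_j<\eta$ and $t_j\to\eta$, and
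$$HD\{[0;a_1,a_2,\dots]:(a_i)\in\Sigma_0\}>d.$$
\end{theorem}

A finite set $\mathcal W$ of words of equal length is \emph{$d$-rich} if $\sum_{w\in\mathcal W}|I(w)|^d\ge2$.

\begin{lemma}\label{words}
Let $\eta>c_F$ and $0<d<D(\eta)$. There are a $d$-rich set $\mathcal W$ and words $\omega_1,\omega_2,\dots$, all with digits at most $\eta$, such that:
\begin{enumerate}
\item $k(x)=\eta$ whenever a tail of $x$ is a concatenation of words of $\mathcal W$ with $\omega_1,\omega_2,\dots$ inserted, in this order, between them;
\item if $(a_i)_{i\ge i_0}$ is a concatenation of words of $\mathcal W$, then $\lambda_i<\eta$ for all $i\ge i_0$, whatever the earlier digits are.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $M_j$ so that $\Sigma_j$ is defined by forbidden words of length at most $M_j$, with $t_0+2^{-M_0}<\eta$. Each $\Sigma_j$ is mixing, since it is transitive and has a fixed point.

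The sum of $|I(w)|^d$ over the words of length $l$ of $\Sigma_0$ tends to infinity with $l$. Extend these words on both sides, by a fixed number of digits independent of $l$, to words of $\Sigma_0$ that begin and end with $M_0$ ones. For large $l$ this gives a $d$-rich set $\mathcal W$. Let $\omega_j$ be a word of $\Sigma_j$ that begins and ends with $M_j$ ones and contains the entries of index $|i|\le j$ of a sequence with $\lambda_0=t_j$.

Let $P$ be a finite concatenation as in (1), whose last insertion is $\omega_j$. Gluing along the runs of ones in $\omega_j$ shows, by induction on $j$, that $\overline1P\overline1\in\Sigma_j$. Hence $k(x)\le\eta$. On the other hand $\omega_j$ produces a value $\lambda_i\ge t_j-2^{1-j}$. This proves (1).

In (2), $\lambda_i<3$ at the first $M_0$ positions. At later positions $\lambda_i\le t_0+2^{-M_0}$.
\end{proof}

\subsection{Pairs of lattices}

Let $\Gamma=\mathrm{SL}_2(\Z)$ and $X=\mathrm{SL}_2(\R)/\Gamma$. We use a right-invariant metric on the group and the Haar probability measure on $X^2$. The group $\mathrm{SL}_2(\R)$ acts diagonally on $X^2$, and by M\"obius maps on the line. Put
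$$\ma_\sigma=\begin{pmatrix}2^{\sigma/2}&0\\0&2^{-\sigma/2}\end{pmatrix},\qquad
\muu_r=\begin{pmatrix}1&r\\0&1\end{pmatrix},\qquad b_{n,x}=\ma_n\muu_{-x},$$
so that $b_{n,x}(y)=2^n(y-x)$. We need the following case of \cite[Theorem 1.1]{LMW}.

\begin{theorem}[Lindenstrauss--Mohammadi--Wang]\label{lmw}
There are absolute constants $A,\kappa>0$ and $b\in\mathbb N$ with the following property. Let $\Omega\subset X^2$ be compact, $z\in\Omega$, $R\ge R_0(\Omega)$ and $2^m\ge R^A$. Then at least one of the following holds.
\begin{enumerate}
\item For every smooth $\varphi$ supported in $\Omega$,
$$\left|\int_0^1\varphi(\ma_m\muu_rz)\,dr-\int_{X^2}\varphi\right|\le C(\Omega)\|\varphi\|_{C^b}R^{-\kappa}.$$
\item The point $z$ is within $(Rm)^A2^{-m}$ of a periodic $\mathrm{SL}_2(\R)$-orbit of volume at most $R$.
\end{enumerate}
\end{theorem}

The orbit of $(g_1\Gamma,g_2\Gamma)$ is periodic exactly when $g_1^{-1}g_2=B/\sqrt{\det B}$ for a primitive integer matrix $B$. Its volume is then a constant multiple of $[\Gamma:\Gamma\cap B\Gamma B^{-1}]\ge\det B$, and $g_1Bg_2^{-1}$ is scalar. Let $|v|$ be the largest absolute value of an entry of the matrix $v$, and let $v^\circ$ be its traceless part. It follows that, if $(h_1\Gamma,h_2\Gamma)$ is within a small distance $\delta$ of such an orbit of volume at most $R$, then some nonzero integer matrix $B$ satisfies
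\begin{equation}\label{near}
|h_1Bh_2^{-1}|=O(\sqrt R),\qquad |(h_1Bh_2^{-1})^\circ|=O(\sqrt R\,\delta).
\end{equation}

\section{Proof of the main theorem}

\subsection{Renormalization}

Fix $N$, two maps $\gamma_1,\gamma_2\in\mathrm{GL}_2(\Z)$, and a closed dyadic interval $I_0$ of generation $n_1\ge0$, that is, of length $2^{-n_1}$. Fix a compact interval $U$ containing $I_0$ in its interior, and a map $\psi$ which is increasing and regular on $U$. Given compact sets $E_1,E_2\subset C_N$, put
$$K_1=U\cap\gamma_1(E_1),\qquad K_2=\{x\in U:\psi(x)\in\gamma_2(E_2)\}.$$
Unless stated otherwise, constants may depend on $N,\gamma_i,I_0,U,\psi$ but not on $E_1,E_2$.

Let $S_j=I_0\cap K_1(2^{-j})\cap K_2(2^{-j})$. Let $(V_j)$ be any decreasing sequence of sets such that $V_j=I_0$ for $j\le n_1$ and $V_j$ is a union of dyadic intervals of generation $j$ for $j\ge n_1$. Put
$$p_j=|S_j\cap V_j|.$$
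A dyadic interval of generation $j\ge n_1$ is \emph{alive} if it lies in $V_j$ and meets $S_j$. Its ancestors in $I_0$ are then alive too. It is contained in $S_{j-1}\cap V_{j-1}$, so
\begin{equation}\label{alive}
\text{the alive intervals of generation $j$ have total length at most }p_{j-1}.
\end{equation}

Let $\mu_x\in\mathrm{SL}_2(\R)$, depending continuously on $x$, be the M\"obius map with the same $2$-jet as $\psi^{-1}$ at $\psi(x)$. Define
$$z_n(x)=(b_{n,x}\Gamma,\ b_{n,x}\mu_x\Gamma)\in X^2.$$
Let $x_I$ be the right endpoint of a dyadic interval $I$ of generation $j$, and write the points of $I$ as $x=x_I-2^{-j}r$ with $0\le r\le1$. Then $b_{j,x}=\muu_rb_{j,x_I}$. The values, first derivatives and second derivatives of $\mu_x^{-1}$ and $\mu_{x_I}^{-1}$ at $x_I$ differ by analytic functions of $x$ of order $|x-x_I|^3$, $|x-x_I|^2$ and $|x-x_I|$ respectively. Therefore
\begin{equation}\label{e}
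e(r):=b_{j,x_I}\mu_{x_I}\mu_x^{-1}b_{j,x_I}^{-1}=\mathrm{Id}+O(4^{-j})\quad\text{in }C^2([0,1]).
\end{equation}
In particular, for $m\le j$,
\begin{equation}\label{flow}
d\big(z_{j+m}(x),\ \ma_m\muu_rz_j(x_I)\big)=O(2^{m-2j}).
\end{equation}

\begin{lemma}\label{local}
There are constants $n_*,C_1$ and a compact set $\mathcal Q\subset\mathrm{SL}_2(\R)$ of maps with no pole in $[0,1]$ such that the following holds. Let $n\ge n_*$, and let $x\in I_0$ be within $2^{1-n}$ of $K_i$. Then there are $h\in\mathcal Q$ and a word $w$ with $|w|\le C_1n$ such that $h\Gamma$ is the $i$-th coordinate of $z_n(x)$, and each point of $[-4,4]$ in one of the sets $b_{n,x}(K_i)$, $h((E_i)_w)$ is within $O(4^{-n})$ of the other.
\end{lemma}

\begin{proof}
We treat $i=2$. For $i=1$, replace $\psi$ by the identity. Take $y\in E_2$ with $\psi^{-1}\gamma_2(y)$ within $2^{1-n}$ of $x$. Among the initial words $w$ of $y$ with $\det(\gamma_2\gamma_w)=1$, take the longest one for which $\psi^{-1}\gamma_2(I(w))$ has length at least $C'2^{-n}$.

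This interval has length $O(2^{-n})$, so $|w|=O(n)$ by \eqref{dist}. If $C'$ is large, the separation of cylinders shows that it contains every point of $K_2$ within $5\cdot2^{-n}$ of $x$. On $\gamma_2(I(w))$ the maps $\psi^{-1}$ and $\mu_x$ differ by $O(8^{-n})$. So $h=b_{n,x}\mu_x\gamma_2\gamma_w$ has the required property. The functions $h,h',1/h',h''$ are uniformly bounded on $[0,1]$, which confines $h$ to a compact set.
\end{proof}

The same choice of words, with a large or a small $C'$, shows the following for $x\in K_i$ close to $I_0$ and $n$ large:
\begin{equation}\label{copy}
\begin{gathered}
K_i\cap[x-2^{-n},x+2^{-n}]\text{ contains, and is contained in, the image of}\\
\text{a follower $(E_i)_w$ with $|w|\asymp n$ under a map of derivative $\asymp2^{-n}$.}
\end{gathered}
\end{equation}

\subsection{Independence of most pairs}

Let $\phi_j$ be the indicator of $[-2^{3-j},2^{3-j}]$, normalized to have integral one. For an integer $\ell$ put $\theta=2^{-\ell/12}$. If $Y_1,Y_2\subset\R$ are compact and $f_i$ is the indicator of $Y_i(4^{-\ell})$, define
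$$\Delta_\ell(Y_1,Y_2)=\sup_{W}\left|\int_Wf_1\,(f_2-f_2*\phi_\ell)\right|,$$
where $W$ runs over the subintervals of $[-1,1]$.

For $\epsilon<\rho/2$, the part of $Y(\rho+\epsilon)\setminus Y(\rho-\epsilon)$ in a bounded interval has measure $O(\epsilon/\rho)$. Hence
\begin{equation}\label{stable}
\text{moving $Y_1,Y_2$ by $O(8^{-\ell})$ changes $\Delta_\ell$ by $O(2^{-\ell})$.}
\end{equation}

\begin{lemma}\label{fourier}
Let $\mathcal Q'\subset\mathrm{SL}_2(\R)$ be a compact set of maps with no pole in $[0,1]$. Uniformly in compact sets $F_1,F_2\subset[0,1]$, the set of $(h_1,h_2)\in\mathcal Q'\times\mathcal Q'$ with $\Delta_\ell(h_1F_1,h_2F_2)>\theta/4$ has Haar measure $O(2^{-\ell/2})$.
\end{lemma}

\begin{proof}
By left invariance of Haar measure, it suffices to fix $h_1,h_2$ in a larger compact set of the same kind and to bound the proportion of $(\tau,\sigma)\in[0,1]\times[0,\theta^2]$ for which
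$$\Delta_\ell(h_1F_1,\muu_\tau\ma_\sigma h_2F_2)>\theta/4.$$
Let $f$ and $g$ be the indicators of the $4^{-\ell}$-neighbourhoods of $h_1F_1$ and $h_2F_2$. Put $g_{\tau,\sigma}(y)=g(2^{-\sigma}(y-\tau))$. This function differs in $L^1$ by $O(\theta^2)$ from the indicator of $(\muu_\tau\ma_\sigma h_2F_2)(4^{-\ell})$. So, for large $\ell$, the displayed inequality implies $|T_a(\tau,\sigma)|>\theta/10$ for some $a$ in a fixed $\theta^2$-net of $[-1,1]$, where
$$T_a(\tau,\sigma)=\int_{-1}^af\,(g_{\tau,\sigma}-g_{\tau,\sigma}*\phi_\ell).$$

Let $f_a=f\,1_{[-1,a]}$. By Plancherel's theorem in $\tau$,
$$\int_0^{\theta^2}\!\!\int_\R|T_a|^2d\tau\,d\sigma
\le C\int|\widehat{f_a}(\xi)|^2\,|1-\widehat{\phi_\ell}(\xi)|^2\int_0^{\theta^2}|\hat g(2^\sigma\xi)|^2d\sigma\,d\xi.$$
The inner integral is $O(\|g\|_2^2/|\xi|)$, and $|1-\widehat{\phi_\ell}(\xi)|^2/|\xi|=O(2^{-\ell})$. So the mean square of $T_a$ on the rectangle is $O(\theta^{-2}2^{-\ell})$. Chebyshev's inequality and a sum over the net bound the proportion by $O(\theta^{-6}2^{-\ell})=O(2^{-\ell/2})$.
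\end{proof}

\subsection{Resonances}

For an integer matrix $B$ put
$$v_j(B,x)=b_{j,x}B\mu_x^{-1}b_{j,x}^{-1}.$$
Its trace does not depend on $j$, and its upper right entry is $2^jP_B(x)$ for a function $P_B$ independent of $j$. In the notation of \eqref{e},
\begin{equation}\label{move}
v_j(B,x)=\muu_r\,v_j(B,x_I)\,e(r)\,\muu_{-r}.
\end{equation}
We call $x$ \emph{$R$-resonant at time $j$} if some $B\ne0$ satisfies
$$|\tr v_j(B,x)|\le R\qquad\text{and}\qquad|v_j(B,x)^\circ|\le R^{-6}.$$
The next lemma is the only place where the exclusion of rational maps is used.

\begin{lemma}\label{res}
Let $R$ be large and $j\ge j(R)$. The points of alive intervals of generation $j$ that are $R$-resonant at time $j$ form a set of measure at most
$$CR^{-2}\sum_{n_1<i<j}2^{-(j-i)/2}p_{i-1}+C(R)\,2^{-j/3}.$$
\end{lemma}

\begin{proof}
Let $i_0=\max\{n_*,n_1+1,\lceil\log_2R\rceil\}$. Consider such a point $x$, with its matrix $B$.

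\emph{First case: $|v_{i_0}(B,x)^\circ|\le1$.} Then $B$ belongs to a finite set depending on $R$, and $|P_B(x)|\le2^{-j}$. For $B=\left(\begin{smallmatrix}\alpha&\beta\\\gamma&\delta\end{smallmatrix}\right)$, the function $P_B(x)$ equals a nowhere vanishing analytic function times
$$\psi(x)(\alpha-\gamma x)+\beta-\delta x.$$
We claim that its zeros have order at most three. Let $x_0$ be a zero. If $\alpha\ne\gamma x_0$, a zero of order four would give $\psi$ the same $3$-jet at $x_0$ as a rational M\"obius map, contradicting regularity. If $\alpha=\gamma x_0$, the expression is $-(x-x_0)(\gamma\psi(x)+\delta)$ with $(\gamma,\delta)\ne(0,0)$, so the order is at most two. Thus this case contributes at most $C(R)2^{-j/3}$.

\emph{Second case: $|v_{i_0}(B,x)^\circ|>1$.} Let $i\in[i_0,j)$ be the last index with $|v_i(B,x)^\circ|>1$. This norm is then at most $2$. Let $I$ be the alive ancestor of generation $i$, and put $v=v_i(B,x_I)$. By \eqref{move} and \eqref{e}, $|\tr v|=O(R)$ and $|v^\circ|\asymp1$.

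By Lemma \ref{local}, $v$ lies in the lattice $h_1M_2(\Z)h_2^{-1}$ for some $h_1,h_2\in\mathcal Q$ determined by $I$. So, given $I$, there are $O(R)$ possible matrices $B$.

Fix one of them. By \eqref{move}, the function $r\mapsto2^iP_B(x_I-2^{-i}r)$ differs by $O(R4^{-i})=O(1/R)$ in $C^2$ from the upper right entry of $\muu_rv^\circ\muu_{-r}$. The latter is a polynomial of degree at most two whose largest coefficient is $\asymp1$. Hence our function, its derivative or its second derivative is bounded away from zero on all of $[0,1]$. So it is at most $\epsilon$ in absolute value on a set of measure $O(\epsilon^{1/2})$.

Resonance at time $j$ requires this with $\epsilon=R^{-6}2^{-(j-i)}$. The contribution of $I$ is therefore $O(R\cdot R^{-3}2^{-(j-i)/2}|I|)$. Sum over $I$ using \eqref{alive}, and then over $i$.
\end{proof}

\subsection{The recursion}

With $A,\kappa,b$ as in Theorem \ref{lmw}, fix integers $A_1\ge\max\{1,(3b+1)/\kappa\}$ and $A_2\ge(A+9)A_1$, and set
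$$\beta_0=\min\Big\{\frac1{100},\frac1{10A_2}\Big\},\qquad p_n^*=\max_{0\le j\le n}2^{-\beta_0(n-j)}p_j.$$
The constant $\beta_0$ is absolute.

\begin{proposition}\label{rec}
For every sufficiently large $\ell$ there is $n(\ell)\ge\ell^2$ with the following property. Let $n\ge n(\ell)$. Suppose that, for $i=1,2$, the followers $(E_i)_w$ with $|w|\le C_1n$ fall into at most $2^{\ell/8}$ classes of $3\ell$-equivalence. Let $f_i$ be the indicator of $K_i(2^{-n-2\ell})$, and put
$$\mathcal J_n=\int_{V_n}f_1\,(f_2*\phi_{n+\ell}).$$
Then
$$\big|\,|S_{n+2\ell}\cap V_n|-\mathcal J_n\big|\le2^{-\ell/15}p_n^*+2^{-n/4}.$$
Neither the threshold for $\ell$ nor $n(\ell)$ depends on $E_1,E_2$ or $(V_j)$.
\end{proposition}

\begin{proof}
The difference to be estimated is the integral over $V_n$ of $f_1(f_2-f_2*\phi_{n+\ell})$. This function is bounded by one in absolute value, and on $I_0$ it vanishes outside $S_n$. Call an alive interval $I$ of generation $n$ \emph{bad} if the integral over $I$ exceeds $\theta|I|$ in absolute value. By \eqref{alive}, the other intervals contribute at most $\theta p_{n-1}$. It remains to bound the total length of the bad intervals.

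Choose a representative of each class of followers. Let $\mathcal B\subset X^2$ be the image of the set of $(h_1,h_2)\in\mathcal Q\times\mathcal Q$ such that $\Delta_\ell(h_1F_1,h_2F_2)>\theta/2$ for some pair of representatives. If $x$ lies in a bad interval, then $\Delta_\ell(b_{n,x}K_1,b_{n,x}K_2)>\theta$. By Lemma \ref{local} and \eqref{stable}, $z_n(x)\in\mathcal B$.

By \eqref{stable} and Lemma \ref{fourier}, the $2\cdot8^{-\ell}$-neighbourhood of $\mathcal B$ has measure $O(2^{\ell/4}2^{-\ell/2})$. So there is a smooth function $\varphi\ge0$, supported in a fixed compact set, such that
$$\varphi=1\text{ within }8^{-\ell}\text{ of }\mathcal B,\qquad\int\varphi=O(2^{-\ell/4}),\qquad\|\varphi\|_{C^b}=O(8^{b\ell}).$$

Put $R=2^{A_1\ell}$, $m=A_2\ell$ and $j=n-m$. Each bad interval lies in an alive interval $I$ of generation $j$. By Lemma \ref{local}, $z_j(x_I)$ lies in a fixed compact set. Apply Theorem \ref{lmw} to this point.

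If alternative (1) holds, then by \eqref{flow} the bad intervals in $I$ have total length at most
$$|I|\int_0^1\varphi(\ma_m\muu_rz_j(x_I))\,dr=O(2^{-\ell/4}|I|).$$
If alternative (2) holds, the distance in it is at most $R^{-8}$. By \eqref{near} and \eqref{move}, every point of $I$ is then $R$-resonant at time $j$.

By \eqref{alive} and Lemma \ref{res}, the total error is at most
$$\theta p_{n-1}+C2^{-\ell/4}p_{j-1}+CR^{-2}\sum_{n_1<i<j}2^{-(j-i)/2}p_{i-1}+C(R)2^{-j/3}.$$
Now $p_i\le2^{\beta_0(n-i)}p_n^*$ and $\beta_0m\le\ell/10$. So the first three terms add up to at most $2^{-\ell/15}p_n^*$ for large $\ell$. The last term is at most $2^{-n/4}$ for large $n(\ell)$.
\end{proof}

\subsection{Upper dimension estimates}

\begin{proposition}\label{upper}
If $E_1,E_2$ are invariant, then
$$\overline{BD}(K_1\cap K_2\cap I_0)\le\max\{HD(E_1)+HD(E_2)-1,\ 1-\beta_0\}.$$
\end{proposition}

\begin{proof}
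Let $HD(E_i)<d_i<1$, and replace $E_i$ by the set $\tilde E_i$ of Lemma \ref{sft}. In this proof constants may depend on these sets, but not on $n$ or $\ell$. Take $V_j=I_0$ for all $j$. The hypothesis of Proposition \ref{rec} holds for all large $\ell$.

The followers of $E_i$ are contained in $E_i$. By \eqref{copy}, the mean of $f_i$ on any interval of length $2^{4-n-\ell}$ meeting $I_0$ is therefore $O(2^{-(1-d_i)\ell})$. On $I_0$, the integrand of $\mathcal J_n$ is supported in $S_{n+\ell-4}$. Covering this set by alive intervals of generation $n+\ell-4$ gives
$$p_{n+2\ell}\le C2^{-(2-d_1-d_2)\ell}p_{n+\ell-5}+2^{-\ell/15}p_n^*+2^{-n/4}\qquad(n\ge n(\ell)).$$

Let $0<\beta<\min\{2-d_1-d_2,\beta_0\}$, and fix a large $\ell$. Choose $H\ge1$ such that $p_j\le H2^{-\beta j}$ for $j<n(\ell)+2\ell$. If this bound holds for all $j<n+2\ell$, then $p_n^*\le H2^{-\beta n}$. Each of the three terms above is then at most $\frac13H2^{-\beta(n+2\ell)}$, because $2\beta<1/15$. So the bound holds for every $j$.

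Since $S_j$ contains the $2^{-j}$-neighbourhood of $K_1\cap K_2\cap I_0$ in $I_0$, the upper box dimension is at most $1-\beta$.
\end{proof}

\subsection{Putting intersections into the level sets}

Put $d_0=1-\beta_0/4$. Fix an absolute integer $m_0$ such that $\varrho=1-2^{4-m_0}$ satisfies $\varrho^{m_0}\ge1/2$ and $\varrho\ge2^{-\beta_0/2}$. The absolute constant $N_0$ will be fixed in Section \ref{end}, and will satisfy $HD(C_{N_0})>d_0$. Thus the set $\mathcal W_0$ of all words of some fixed length with digits at most $N_0$ is $d_0$-rich.

We say that the data $\gamma_1,\gamma_2,I_0,\psi$ are \emph{in thick position} if, for $E_1=E_2=C_{N_0}$ and $i=1,2$:
\begin{enumerate}
\item[(T1)] every point of $I_0$ is within $2^{-n_1-m_0-1}$ of $K_i$;
\item[(T2)] for every $n$, a subinterval of $I_0$ of length $2^{m_0-n}$ meets at most one gap of $K_i$ longer than $2^{-n}$.
\end{enumerate}

\begin{lemma}\label{crude}
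In thick position, with $E_1=E_2=C_{N_0}$ and $V_j=I_0$ for all $j$, we have $p_0=|I_0|$ and $p_n\ge\varrho\,p_{n-1}$ for all $n\ge1$.
\end{lemma}

\begin{proof}
By (T1), $p_n=|I_0|$ for $n\le n_1+m_0+1$. For larger $n$, a point of $S_{n-1}\setminus S_n$ lies in a gap of $K_1$ or $K_2$ longer than $2^{-n}$, and each gap contains such points in measure at most $2^{1-n}$. The point also lies in an alive interval of generation $n-m_0$. By (T2) and \eqref{alive},
$$p_{n-1}-p_n\le2^{2-m_0}p_{n-m_0-1}.$$
By induction $p_{n-m_0-1}\le\varrho^{-m_0}p_{n-1}\le2p_{n-1}$, and the claim follows.
\end{proof}

For $i=1,2$, let $d_0\le d_i<1$, let $\mathcal W_i$ be $d_i$-rich, and let $\omega_{i,1},\omega_{i,2},\dots$ be words, possibly empty. Assume that all digits are at most $N$ and that $N\ge N_0$. Given integers $J_0<J_1<\cdots$, let $E_i$ be the set of numbers whose expansion is built as follows. It starts with $J_0$ words of $\mathcal W_0$ and continues with words of $\mathcal W_i$. The word $\omega_{i,j}$ is inserted after the $J_j$-th word taken from $\mathcal W_i$.

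\begin{proposition}\label{lower}
Suppose that the data are in thick position, and let $0<\epsilon<\beta_0/10$. Then $(J_j)$ can be chosen so that
$$HD(K_1\cap K_2\cap I_0)\ge d_1+d_2-1-3\epsilon.$$
\end{proposition}

\begin{proof}
\emph{Local estimates.} Consider digit positions at which only the first $j$ insertions play a role. The following two facts hold with constants that may depend on $j$ and on the words, but not on the positions $J_0,J_1,\dots$.

First, the $3\ell$-class of $(E_i)_w$ is determined by the last, incomplete block of $w$, by whether $w$ ends in the initial segment, and by the relative positions of the insertions and of the end of the initial segment, when these are within $3\ell$ digits. So there are $O_j(\ell)$ classes.

Second, choose the blocks independently, with probabilities proportional to $|I(w)|^{d}$. Here $d=d_i$ for followers that start after the initial segment, and $d=d_0$ for the others. By richness and \eqref{dist}, a concatenation $P$ of blocks has probability at most $|I(P)|^d$. Each insertion changes this estimate by a constant factor. So the resulting measure on a follower gives mass $O_j(\rho^d)$ to intervals of length $\rho$, and the $\rho$-neighbourhood of the follower has measure at least $c_j\rho^{1-d}$.

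By \eqref{copy}, we can therefore choose large integers $\ell_0<\ell_1<\cdots$ such that, with $\ell=\ell_j$ and as long as only $j$ insertions play a role, the hypothesis of Proposition \ref{rec} holds and
\begin{equation}\label{dens}
\big|K_i(2^{-\ell}\rho)\cap[x-\rho,x+\rho]\big|\ge2^{-(1-d+\epsilon)\ell}\rho
\end{equation}
for small dyadic $\rho$ and $x\in K_i$ close to $I_0$. In \eqref{dens} we may always take $d=d_0$, and we may take $d=d_i$ once $\rho$ is small in terms of $J_0$.

\emph{Choice of the positions.} We may assume that $n(\ell)$ is increasing. Put $\nu_j=n(\ell_j)+\ell_j$. Define times $\tau_0=\nu_0$ and
$$\tau_{a+1}=\tau_a+\ell_j\qquad\text{when }\nu_j\le\tau_a<\nu_{j+1}.$$
As $J_0\to\infty$, the sets $E_i$ converge to $C_{N_0}$ in the Hausdorff metric. By Lemma \ref{crude}, we can choose $J_0$ such that $p_0=|I_0|$ and $p_n\ge2^{-\beta_0}p_{n-1}$ for $n\le\tau_0$, provided $V_{\tau_0}=I_0$. For $j\ge1$, take $J_j$ to be so large a multiple of $\nu_j$ that the $j$-th insertion plays no role at times $\tau_a<\nu_j$. This fixes $E_1$ and $E_2$.

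\emph{The induction.} Let $\beta=2-d_1-d_2+3\epsilon$, and let $0<s<1-\beta$. Suppose that $K_1\cap K_2\cap I_0$ is covered by open intervals $Y$ of very small length with $\sum|Y|^s\le1/4$. Cover each of them by two dyadic intervals of length less than $2|Y|$, and let $V_j$ be what remains of $I_0$ after removing those of generation at most $j$. Then
\begin{equation}\label{removed}
|V_n\setminus V_{n+2\ell}|\le2^{-(1-s)n},
\end{equation}
and the left side vanishes until $n$ is as large as we wish.

We prove by induction on $a$ that
\begin{equation}\label{growth}
p_{\tau_{a+1}}\ge2^{-\beta_a(\tau_{a+1}-\tau_a)}p_{\tau_a}.
\end{equation}
Here $\beta_a=\beta$ once \eqref{dens} is available with $d=d_i$ for both sets, and $\beta_a=\beta_0/2+3\epsilon$ for the finitely many earlier steps. In both cases $\beta_a<\beta_0$.

Write $\ell=\tau_{a+1}-\tau_a$ and $n=\tau_a-\ell\ge n(\ell)$. The earlier steps have length at most $\ell$, and $(p_j)$ is nonincreasing. So the induction hypothesis and the choice of $J_0$ give
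\begin{equation}\label{star}
p_n^*\le2^{\beta_0\ell}p_{n+\ell}^*\le2^{2\beta_0\ell}p_{n+\ell},\qquad p_{n+\ell}\ge|I_0|2^{-\beta_0(n+\ell)}.
\end{equation}

Put $\rho=2^{-n-\ell}$, and let $x\in S_{n+\ell}$. Apply \eqref{dens} at points of $K_1$ and $K_2$ within $\rho$ of $x$. This bounds $f_2*\phi_{n+\ell}$ from below on $[x-2\rho,x+2\rho]$, and it bounds the mean of $f_1$ there from below. Hence
$$\int_{x-2\rho}^{x+2\rho}f_1\,(f_2*\phi_{n+\ell})\ge\tfrac1{16}\,2^{-(\beta_a-\epsilon)\ell}\rho.$$
Integrate over the points $x\in S_{n+\ell}\cap V_n$ at distance at least $2\rho$ from the endpoints of the intervals of generation $n$. By \eqref{alive},
$$\mathcal J_n\ge\tfrac1{64}\,2^{-(\beta_a-\epsilon)\ell}\big(p_{n+\ell}-2^{2-\ell}p_{n-1}\big).$$
Proposition \ref{rec} now gives
$$p_{n+2\ell}\ge\tfrac1{64}\,2^{-(\beta_a-\epsilon)\ell}p_{n+\ell}-2^{1-\ell/15}p_n^*-2^{-n/4}-|V_n\setminus V_{n+2\ell}|.$$

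We claim that each subtracted term is at most $2^{-\ell/25}p_{n+\ell}$. For the first two this follows from \eqref{star} and $n\ge\ell^2$, if $\ell_0$ was chosen large. For the third, the induction gives $p_{n+\ell}\ge c\,2^{-\beta(n+\ell)}$ with $c$ independent of the cover. Since $\beta<1-s$ and $\ell\le\sqrt n$, the claim follows from \eqref{removed} when the intervals of the cover are small enough. As $\beta_a<1/100$, this proves \eqref{growth}.

In particular every $S_n\cap V_n$ is nonempty. These nested compact sets have a common point, which lies in $K_1\cap K_2\cap I_0$ and in no interval of the cover. This is a contradiction, so $HD(K_1\cap K_2\cap I_0)\ge s$.
\end{proof}

\subsection{End of the proofs}\label{end}

\begin{lemma}\label{position}
For a sufficiently large absolute constant $N_0$, the following hold.
\begin{enumerate}
\item If $\psi$ is increasing and regular on some nondegenerate interval, there are $\gamma_1,\gamma_2$ and $I_0$ in thick position.
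\item If $s\in[1/2,3/2]$ is irrational, then $\psi(x)=x-s$, $\gamma_1(y)=y$ and $\gamma_2(y)=-y$ are in thick position for some $I_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (2) the two sets are $C_{N_0}$ and $s-C_{N_0}$. Take $I_0$ of length $1/16$ in the middle half of $[0,1]\cap[s-1,s]$, and apply Lemma \ref{gaps}.

For (1), restrict to an interval on which $\psi'$ varies by a factor of at most two. If the lattice $b_{n,y}\Z^2$ has a nonzero vector with both coordinates at most $\delta<1$ in absolute value, then $|y-p/q|\le\delta2^{-n/2}/q$ for some $1\le q\le\delta2^{n/2}$. For large real $n$, such $y$ fill a proportion at most $3\delta^2$ of any fixed interval.

Moreover, for large $n$, the element $b_{n,x}\mu_x$ is within an absolute distance of $b_{n',\psi(x)}$, where $2^{n'}=2^n/\psi'(x_0)$ and $x_0$ is a fixed point of the interval. By Mahler's compactness criterion, for every large $n$ there is $x$ in the middle half of the interval such that $z_n(x)$ lies in an absolute compact set.

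Every $\Gamma$-orbit in the projective line meets $(1/4,3/4)$. By compactness, we can therefore choose $\gamma_1,\gamma_2\in\Gamma$ such that $h_1=b_{n,x}\gamma_1$ and $h_2=b_{n,x}\mu_x\gamma_2$ lie in an absolute compact set and $h_i^{-1}(0)\in[1/4,3/4]$.

On an absolute neighbourhood of $0$, each $h_i^{-1}$ takes values in $[1/5,4/5]$ and has derivative bounded above and below by absolute constants. For large $n$ this remains true when $\mu_x$ is replaced by $\psi^{-1}$. By Lemma \ref{gaps}, (T1) and (T2) hold on a dyadic interval $I_0\ni x$ of length $c2^{-n}$, with $c$ absolute, once $N_0$ is large.
\end{proof}

Fix $N_0\ge4$ as in Lemma \ref{position}, with $HD(C_{N_0})>d_0$, and put $\eta_0=N_0+3$. For $\eta\ge\eta_0$ we have $\eta>c_F$ and $D(\eta)>d_0$.

\begin{proof}[Proof of Theorem \ref{slice}]
For (1), cover $I$ by finitely many small dyadic intervals and apply Proposition \ref{upper}. If $\psi$ is decreasing, use $-\psi$ and $\gamma_2(y)=-y$.

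The upper bound in (2) follows from (1), since $2HD(C_N)-1>1-\beta_0$. For the lower bound, let $d_0\le d<HD(C_N)$. The set of all words of a large length with digits at most $N$ is $d$-rich. Apply Lemma \ref{position}(2) and Proposition \ref{lower}, with empty insertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Upper bound.} Let $\epsilon>0$ and $N>\max\{\eta,\eta'\}$. For large $j$, let $E$ be the set of $[0;a_1,a_2,\dots]\in C_N$ such that
$$[a_i;a_{i+1},\dots]+[0;a_{i-1},\dots,a_{i-j}]\le\eta+\epsilon\qquad\text{for all }i>j.$$
This set is compact and invariant, and it contains a tail of every $x$ with $k(x)\le\eta$. Also $k\le\eta+2\epsilon$ on $E$, so $HD(E)\le D(\eta+2\epsilon)$. Define $E'$ in the same way for $\eta'$.

The map $\psi$ is regular near all but countably many points. So, apart from a countable set, the second set in the theorem is covered by countably many sets of the form $K_1\cap K_2\cap I_0$ built from $E$ and $E'$, for $\psi$ or $-\psi$. We have $D(\eta)+D(\eta')-1>1-\beta_0$. Proposition \ref{upper} and the continuity of $D$ give the upper bound.

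\emph{Lower bound.} Since $k(-y)=k(y)$, we may assume that $\psi$ is increasing and regular on an interval. Choose a thick position by Lemma \ref{position}(1). Let $d_0\le d_1<D(\eta)$ and $d_0\le d_2<D(\eta')$, and take the words given by Lemma \ref{words} for $(\eta,d_1)$ and $(\eta',d_2)$.

For the sets of Proposition \ref{lower}, we have $k=\eta$ on $E_1$ and $k=\eta'$ on $E_2$. So every $x\in K_1\cap K_2$ satisfies $k(x)=\eta$ and $k(\psi(x))=\eta'$. Let $\epsilon\to0$, $d_1\to D(\eta)$ and $d_2\to D(\eta')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forms}]
If $\xi\in\mathcal F(t)$, letting $p/q$ tend to either root shows that $k(\xi)\le t$ and $k(\xi-t)\le t$. This gives the upper bound $D(t)$ for every $t$. For irrational $t$, Theorem \ref{main} gives the upper bound $2D(t)-1$.

For the lower bounds, let $d_0\le d<D(t)$, and take $\mathcal W$ from Lemma \ref{words} with $\eta=t$. Write $t=a_0+s$ with $a_0\in\Z$ and $s\in[1/2,3/2)$. Suppose that $x=[0;a_1,\dots]$ and $y=[0;a_{-1},\dots]$ satisfy $x+y=s$, and that each expansion consists of finitely many digits at most $N_0$ followed by words of $\mathcal W$.

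Then $\lambda_0=t$. At the initial digits, $\lambda_i<N_0+2<t$. At all other positions, $\lambda_i<t$ by Lemma \ref{words}(2). So the form with roots $a_0+x$ and $-y$ has Markov value $t$, and $a_0+x\in\mathcal F(t)$.

If $t$ is irrational, Lemma \ref{position}(2) and Proposition \ref{lower}, with empty insertions, give a set of such $x$ of dimension at least $2d-1-3\epsilon$. If $t$ is an integer, then $s=1$, and we use the identity
$$[0;2,P]+[0;1,1,P]=1,$$
where $P$ is any infinite concatenation of words of $\mathcal W$. Since $\mathcal W$ is $d$-rich, these $x$ form a set of dimension at least $d$. Let $d\to D(t)$ and $\epsilon\to0$.
\end{proof}

\appendix
\section{Sets of finite type and gaps}

\begin{proof}[Proof of Lemma \ref{sft}]
Since $HD(E)<d$ and $E$ is compact, we can cover $E$ by intervals $I(w_1),\dots,I(w_r)$ with $\sum|I(w_i)|^d<1/2$. Let $\tilde E$ be the set of $x\in C_N$ all of whose iterates under $G$ begin with one of the $w_i$. It is compact and invariant, and it contains $E$. A follower $\tilde E_w$ depends only on the last $\max|w_i|$ digits of $w$, so there are finitely many.

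Every point of $\tilde E$ is an infinite concatenation of the $w_i$. By \eqref{dist}, the sum of $|I(P)|^d$ over all finite concatenations $P$ is at most
$$\sum_{j\ge0}\Big(2\sum_i|I(w_i)|^d\Big)^j<\infty.$$
Stop each concatenation as soon as $|I(P)|<\rho$. Then $|I(P)|\ge c\rho$, so $\tilde E$ is covered by $O(\rho^{-d})$ intervals of length less than $\rho$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{gaps}]
Each bounded gap separates $C_N\cap I(w,a)$ from $C_N\cap I(w,a+1)$ for some word $w$ and some $a<N$. These two pieces are the images of $a+C_N$ and $a+1+C_N$ under $y\mapsto\gamma_w(1/y)$. This map has absolutely bounded distortion on $[a,a+2]$.

The sets $a+C_N$ and $a+1+C_N$ have diameter at least $1/2$, and the gap between them is at most $2/N$. So both pieces adjacent to our gap have diameter at least $cN$ times its length, which gives the first claim.

The convex hulls of these pieces contain only gaps whose words are longer than $w$. Given two gaps, take one whose word is at least as long as the other's. It is separated from the other gap by one of its adjacent pieces, which gives the second claim.
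\end{proof}

\end{document}
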